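\documentclass{article}
\usepackage{lmodern}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Failure of Eliasson's theorem for quasiperiodically forced\\ analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:}
For every Diophantine frequency vector, we construct real analytic quasiperiodically forced circle diffeomorphisms which are arbitrarily close to a rotation, have a Diophantine fibered rotation number, and have non zero Lyapunov exponents. They are neither reducible nor almost reducible. This answers in the negative the question of Fayad and Krikorian on a nonlinear Eliasson theorem.

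\section{Introduction}

\subsection{Presentation of the result}

Let $\T=\R/\Z$ and let $\|\cdot\|$ be the distance to the nearest integer. Fix $d\geq1$ and a vector $\alpha\in\R^d$ which is Diophantine: for some $\gamma_0,\tau_0>0$,
\[ \|\langle k,\alpha\rangle\|\geq\gamma_0|k|^{-\tau_0},\qquad \forall k\in\Z^d\setminus\{0\}. \]
A quasiperiodically forced circle diffeomorphism is a map of $\T^d\times\T$ of the form
\begin{equation}\label{qpf}
F(x,y)=(x+\alpha,\;y+f(x,y)),
\end{equation}
where $f:\T^d\times\T\to\R$ satisfies $1+\partial_yf>0$. In other words, $F$ is a cocycle with values in the group of circle diffeomorphisms. The basic example is the projective action of an $SL(2,\R)$-cocycle homotopic to the identity. We take $f$ real analytic, and write $|f|_r$ for the supremum of its holomorphic extension to the strip where all imaginary parts are less than $r$ in absolute value.

\bigskip
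\textbf{Invariants:} The Birkhoff averages of $f$ converge along every orbit to the same number $\rho(F)$, the fibered rotation number (\cite{H}). The Lyapunov exponent of an invariant probability measure is the integral of $\log(1+\partial_yf)$ against that measure.

\bigskip
\textbf{Reducibility:} The map $F$ is called reducible if a smooth diffeomorphism $(x,y)\mapsto(x,H(x,y))$ conjugates it to a translation. It is called almost reducible if such diffeomorphisms can bring it arbitrarily close to the set of translations. We only ask for closeness in the $C^1$ topology, which makes our result stronger.

For analytic $SL(2,\R)$-cocycles, Eliasson's theorem \cite{E} provides a neighbourhood of the rotations in which every cocycle such that $(\alpha,\rho(F))$ is Diophantine is reducible. The point is that the neighbourhood depends on $\alpha$ but not on the Diophantine constants of $(\alpha,\rho(F))$. Fayad and Krikorian (\cite{FK}, Section 5) asked whether there is a nonlinear Eliasson theorem, that is, whether the same statement holds for all smooth maps \eqref{qpf}. We show that it fails for every Diophantine $\alpha$, even in the analytic class.

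\begin{theorem}\label{main}
Let $d\geq1$, let $\alpha\in\R^d$ be Diophantine, and let $\rho_0\in\R$ and $r,\varepsilon>0$. There is a compact set $\mathcal R\subset\R$ of positive Lebesgue measure such that, for every $\rho\in\mathcal R$, there is a real analytic map $F$ of the form \eqref{qpf} satisfying:
\begin{enumerate}
\item $|f-\rho_0|_r<\varepsilon$,
\item $\rho(F)=\rho$,
\item $F$ has an ergodic measure with a negative Lyapunov exponent and an ergodic measure with a positive Lyapunov exponent.
\end{enumerate}
\end{theorem}

For almost every $\rho\in\mathcal R$, the vector $(\alpha,\rho)$ is Diophantine. Yet $F$ is not topologically conjugate to a translation, and it is not almost reducible (Corollary \ref{cor}). Contraction in the fibers together with a non resonant rotation number is the situation usually described as a strange non-chaotic attractor. Such attractors therefore occur under arbitrarily weak analytic forcing with a fixed Diophantine frequency, the golden mean for instance.

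\subsection{Discussion}

In $SL(2,\R)$, Eliasson's theory has been extended in several directions. Chavaudret \cite{C} obtained almost reducibility on strips of fixed width. Chatal and Chavaudret \cite{CC} obtained it in ultradifferentiable classes, under a Brjuno-R\"ussmann condition adapted to the class. For $d=1$, Liouville frequencies are treated in \cite{AFK} and \cite{HY}. The norms used in \cite{CC} are dominated by analytic norms, so Theorem \ref{main} gives counterexamples in all those classes as well.

\bigskip
The known nonlinear reducibility theorems have a smallness condition which depends on the arithmetic of the rotation number. This is the case for the classical KAM theorem (see \cite{K} for a general version), and for the theorem of Krikorian, Wang, You and Zhou \cite{KWYZ}, which allows non-Brjuno forcing. Theorem \ref{main} shows that this dependence cannot be removed.

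\bigskip
Non zero exponents without uniform hyperbolicity were found by Herman \cite{H}, and through multiscale analysis by Young \cite{Y} and Bjerkl\"ov \cite{B}. J\"ager \cite{J1,J2} extended the multiscale method to nonlinear circle maps; see also \cite{WJ}, and \cite{R} for fiber maps with two attracting points. These constructions do not approach the rotations at a fixed Diophantine frequency. In the linear case, Eliasson's theorem forbids it.

Berger, Gourmelon and Helfter \cite{BGH} showed that every diffeomorphism of $\T^2$ isotopic to the identity is a total renormalization of a map $C^\infty$-close to the identity. Their construction uses compactly supported perturbations and does not keep a prescribed translation as a factor. Here the map has to be analytic and $\alpha$ is given, so we cannot prescribe the renormalized map and then invoke a known example.

\subsection{Comments on the proof}

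Our construction is loosely related to the treatment of resonances in \cite{CC}, which follows \cite{E} and \cite{C}. There, a resonance is cancelled by a change of variables $\Phi$ which is far from the identity, and the constant part of the system is then small. Corrections are made in the new variables and carried back by conjugation with $\Phi$. They remain close to the identity, on a domain which does not shrink to nothing.

We use an analogous operation for circle maps, at the resonance $q\rho\approx1$. The map $\Phi$ is now the time coordinate of a flow on the circle which has a bottleneck. Two things differ from the linear case. First, the size of the corrections which can be carried back does not depend on the order $q$ of the resonance. Second, the small constant left by the cancellation, $\eta=q\alpha-p$, is the \emph{forcing frequency} of the new system. We thus obtain a perturbation of fixed size with an arbitrarily slow frequency, and this is no longer a perturbative situation. The construction is summarized by the diagram
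\[
\Sigma(0,\alpha,f_E)\ \underset{\text{Prop.\ \ref{renorm}}}{\overset{\text{bottleneck}}{\longrightarrow}}\ \Sigma(\alpha,\eta,\varphi_E)\ \underset{\text{Prop.\ \ref{renorm}, Lemma \ref{lock}}}{\overset{\text{slow flow}}{\longrightarrow}}\ \text{the model \eqref{model}},
\]
where $E$ is a parameter, the first system is the map of Theorem \ref{main}, and the model contracts by a factor $e^{-c/\eta}$ outside a very small set.

Running a renormalization backwards by analytic gluing is an idea from \cite{V} and \cite{Yo}. The strongly contracting transition map is of the kind studied by Guckenheimer and Ilyashenko \cite{GI}. The amplification of a small perturbation placed between a contraction and an expansion also appears in \cite{BGH}.

\bigskip
The model is studied by a multiscale analysis with exclusion of parameters, in the tradition of \cite{FSW,Y,B,J1}. There are two specific difficulties. The attracting branches are numerous and they merge, so that critical points multiply and resonate with each other. We exclude only the resonances between critical points of opposite signs, and we handle the others by monotonicity. Also, a large set of parameters could consist entirely of mode-locked maps. We therefore estimate the measure of the excluded \emph{rotation numbers}.

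\section{Notations}

Until Section \ref{final}, we assume $d=1$ and $0<\alpha<1$. All holomorphic functions are real on real points, and all functions of $\psi$ are $1$-periodic in $\psi$.

Let $\gamma\in[0,1)$, $\omega\in(0,1)$, and let $\varphi$ be a function on $\T^2$. We denote by $\Sigma(\gamma,\omega,\varphi)$ the family of recursions
\[ s_{n+1}=s_n+\varphi(s_n,\ \psi+n\omega+\gamma s_n),\qquad \psi\in\R. \]
They describe the orbits of the map $(s,\psi)\mapsto(s+\varphi(s,\psi+\gamma s),\psi+\omega)$, which commutes with
\[ D(s,\psi)=(s+1,\psi-\gamma). \]
For $\gamma=0$ and $\omega=\alpha$, this map is a lift of \eqref{qpf}, with the variables written in the opposite order.

\begin{definition}
A family of recursions on $\R$ is \emph{non neutral} if there is $c>0$ such that there exist orbit segments of arbitrarily large length $n$ along which the derivative is at most $e^{-cn}$, and orbit segments of arbitrarily large length $n$ along which it is at least $e^{cn}$.
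\end{definition}

Given $r\geq1$ and $0<a\leq2$, we use the complex domains
\begin{align*}
Q_a&=\{|\re s|<a/100,\ |\im s|<2ar,\ |\im\psi|<2r\},\\
\Omega_a&=\{-a/100<\re s<1+a/100,\ |\im s|<2ar,\ |\im\psi|<2r\}.
\end{align*}
A domain written as a subscript indicates a supremum norm. We write $id+u$ for the map $(s,\psi)\mapsto(s+u(s,\psi),\psi)$.

\section{Cohomological equation}

The constants in this section depend only on $r$. In particular, they do not depend on $\gamma$.

\begin{lemma}\label{linear}
Let $1\leq a'<a\leq2$ and let $v$ be holomorphic and bounded on $Q_a$. There is a holomorphic function $u$ on $\Omega_{a'}$ such that
\[ u\circ D-u=v\ \text{ on }Q_{a'},\qquad |u|_{\Omega_{a'}}\leq \frac{C}{a-a'}|v|_{Q_a}. \]
\end{lemma}

\begin{proof}
Consider the rectangle of the $s$-plane which defines $Q_{(a+a')/2}$. Let $\Gamma_-$ and $\Gamma_+$ be the left and right halves of its boundary, both oriented upwards, and put
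\[ I_\pm(s,\psi)=\frac1{2i\pi}\int_{\Gamma_\pm}\frac{e^{-(\xi-s)^2}}{\xi-s}\,v(\xi,\psi)\,d\xi. \]
In the strip $|\im s|<2a'r$, the function $I_+$ is holomorphic for $\re s<a'/100$, and $I_-$ is holomorphic for $\re s>-a'/100$. There they are bounded by $C(a-a')^{-1}e^{-(\re s)^2/2}|v|_{Q_a}$. By Cauchy's formula, $I_+-I_-=v$ on $Q_{a'}$. Hence
\[ u=\sum_{n\geq0}I_-\circ D^n+\sum_{n\geq1}I_+\circ D^{-n} \]
has the required properties.
\end{proof}

\begin{lemma}\label{glue}
Let $K=id+v$, with $v$ holomorphic on $Q_2$ and $|v|_{Q_2}$ small enough. There is a holomorphic map $U=id+u$, with $|u|_{\Omega_1}\leq C|v|_{Q_2}$, such that
\[ U\circ D=D\circ U\circ K\quad\text{on }Q_{1/2}. \]
\end{lemma}

\begin{proof}
Let $a_n=\frac32+2^{-n-1}$ and $K_0=K$. Given $K_n=id+v_n$ on $Q_{a_n}$, solve $u_n\circ D-u_n=v_n$ by Lemma \ref{linear} with $a'=(a_n+a_{n+1})/2$. Put
\[ U_n=id+u_n,\qquad K_{n+1}=U_n\circ K_n\circ(D^{-1}U_nD)^{-1}. \]
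The first order term of $v_{n+1}$ is $u_n+v_n-u_n\circ D=0$. By Cauchy's estimates, if $4^n|v_n|_{Q_{a_n}}$ is small, then $K_{n+1}$ is defined on $Q_{a_{n+1}}$ and
\[ |v_{n+1}|_{Q_{a_{n+1}}}\leq C8^n|v_n|^2_{Q_{a_n}}. \]
For $|v|_{Q_2}$ small enough, induction gives $|v_n|_{Q_{a_n}}\leq16^{-n}|v|_{Q_2}$ and $|u_n|\leq C8^{-n}|v|_{Q_2}$. So $U^{(n)}=U_{n-1}\circ\dots\circ U_0$ converges uniformly on $\Omega_1$ to a map $U$ with the stated bound. Finally, we pass to the limit in the identity $K_n\circ D^{-1}U^{(n)}D=U^{(n)}\circ K$.
\end{proof}

\section{Renormalization}

Let $r\geq1$, $M\geq1$ and $\lambda>0$. We consider vector fields
\[ X=\lambda h(s,\psi)\,\partial_s+\omega\,\partial_\psi, \]
and denote their flows by $X^t$.

\begin{definition}\label{adm}
The function $h$ is \emph{$(r,M,\lambda)$-admissible for $(\gamma,\omega)$} if:
\begin{itemize}
\item $h$ is entire and $h\circ D=h$;
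\item $|h|\leq M$ on $\mathcal S=\{|\im s|\leq8r,\ |\im\psi|\leq4r+20r\omega/\lambda\}$;
\item $\re h\geq\frac12$ on $\mathcal S\cap\{|\re s|\leq\frac1{20}\}$;
\item for every $z\in\R$, the trajectory of $(0,z)$ reaches the line $s=1$, after a time denoted by $\Theta(z)$.
\end{itemize}
\end{definition}

The next proposition allows us to add a small delay of our choice at each crossing of a line $s\in\Z$. Its constants do not depend on the size of $\Theta$.

\begin{proposition}\label{renorm}
Assume $\lambda M\leq10^{-3}$. There are $r'\geq1$ and $\varepsilon'>0$, depending only on $r,M,\lambda$, with the following property. Let $h$ be $(r,M,\lambda)$-admissible for $(\gamma,\omega)$, and let $k$ be a function on $\T^2$ with $|k|_{r'}\leq\varepsilon'$. Consider the family of recursions
\begin{equation}\label{times}
t_{j+1}=t_j+k_j+\Theta(z_j+\omega k_j),\qquad z_j=\psi+j\gamma+\omega t_j,\quad k_j=k(t_j,z_j),\qquad\psi\in\R.
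\end{equation}
Then there is a function $\varphi$ on $\T^2$ such that:
\begin{enumerate}
\item $|\varphi|_r\leq2\lambda M$;
\item if \eqref{times} has an orbit with $t_j/j\to\vartheta$, then $\Sigma(\gamma,\omega,\varphi)$ has an orbit with $s_n/n\to1/\vartheta$;
\item if \eqref{times} is non neutral, so is $\Sigma(\gamma,\omega,\varphi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{The change of variables.} Near $s=0$, let $\Phi(\tau,z)=X^\tau(0,z)$. Then $\psi=z+\omega\tau$, and $\Phi$ conjugates $(\tau,z)\mapsto(\tau+1,z)$ to $X^1$. Put
\[ K=\Phi\circ\tilde K\circ\Phi^{-1},\qquad \tilde K(\tau,z)=\big(\tau-k(-\tau,z),\ z+\omega k(-\tau,z)\big). \]
The map $K$ preserves $\psi$. It commutes with $X^1$ because $k$ is periodic.

We extend $K$ to $Q_2$. For $(s,\psi)\in Q_2$, the coordinates $(\tau,z)$ are obtained by integrating
\[ \frac{d\tau}{ds}=\frac1{\lambda h},\qquad\frac{d\psi}{ds}=\frac{\omega}{\lambda h} \]
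along the segment joining $s$ to $0$. Since $|h|\geq\frac12$ there, $|\tau|\leq10r/\lambda$, and $\psi$ moves by at most $10r\omega/\lambda$. So the solution stays well inside $\mathcal S$, and $k=k(-\tau,z)$ is defined if $r'=12r/\lambda$.

Let $\tilde\tau(\cdot)$ be the elapsed time, as a function of the first coordinate, along the solution starting from $(0,z+\omega k)$. By Gronwall's lemma, $\tilde\tau(s)=\tau+O(|k|_{r'})$. Moreover $|\tilde\tau'|\geq1/(\lambda M)$, and $\tilde\tau''$ is bounded near $s$. So the equation $\tilde\tau(\tilde s)=\tau-k$ has a unique solution $\tilde s=s+O(|k|_{r'})$, which is holomorphic in $(s,\psi)$. Thus $K=id+v$ with $|v|_{Q_2}=O(|k|_{r'})$. All these constants depend only on $r,M,\lambda$.

\bigskip
\textbf{Gluing.} Let $U$ be given by Lemma \ref{glue}. If $\varepsilon'$ is small, then $\mathcal F=U\circ X^1\circ U^{-1}$ is holomorphic on $\Omega_{3/4}$. It moves $s$ by at most $2\lambda M$ and translates $\psi$ by $\omega$. Since $X^1$ commutes with $K$ and $D$, we have near $s=0$
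\[ \mathcal FD=UX^1DK^{-1}U^{-1}=UDK^{-1}X^1U^{-1}=D\mathcal F. \]
Hence $\mathcal F$ extends to a map which commutes with $D$. It has the form $(s+\varphi(s,\psi+\gamma s),\psi+\omega)$ with $\varphi$ periodic, and property 1 holds.

\bigskip
\textbf{Correspondence of orbits.} On a neighbourhood of the real strip $j\leq s\leq j+1$, the chart $U^{-1}D^{-j}$ conjugates $\mathcal F$ to $X^1$. The transition from the chart $j-1$ to the chart $j$ is $KD^{-1}$.

Consider an orbit $(s_n,\psi+n\omega)$ of $\mathcal F$. In the chart $j-1$, it is the restriction to integer times of a trajectory of $X$. Let $t_j$ be the time at which this trajectory reaches $s=1$. After applying $D^{-1}$, the points of the orbit near the crossing are $\Phi(n-t_j,z_j)$, and $K$ sends them to $\Phi(n-t_j-k_j,z_j+\omega k_j)$. In the chart $j$, the orbit therefore follows the trajectory which leaves $(0,z_j+\omega k_j)$ at time $t_j+k_j$. This is \eqref{times}. Conversely, every orbit of \eqref{times} arises in this way.

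The differences $t_{j+1}-t_j$ lie between two positive constants, and $|s_n-j|\leq2$ for $t_j\leq n\leq t_{j+1}$. This gives property 2. For a fixed integer $n$ with $|n-t_j|\leq1$, the derivative $\partial s_n/\partial t_j$ lies between two negative constants. So the derivatives along corresponding orbit segments agree up to a bounded factor, which gives property 3.
\end{proof}

\section{A slow flow}

We now take $(\gamma,\omega)=(\alpha,\eta)$ with $\eta$ small, and we write $N=1/\eta$.

\begin{lemma}\label{lock}
Let $r\geq1$. There is $M\geq1$ such that, for every $\lambda>0$, there are $c,C>0$ with the following property. For every small enough $\eta>0$, there is a function $h$ which is $(r,M,\lambda)$-admissible for $(\alpha,\eta)$, such that
\[ G(z)=z+\alpha+\eta\Theta(z) \]
is the lift of a circle diffeomorphism and satisfies, with $\zeta=e^{-cN}$:
\begin{enumerate}
\item if $\|z\|>\zeta$, then $G'(z)<\zeta$;
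\item if $\|G(z)\|>\zeta$, then $G'(z)>\zeta^{-1}$;
\item $G([\zeta,1-\zeta])\subset[2-\zeta,2+\zeta]$;
\item $|\log G'|\leq CN$ and $|G''|\leq e^{CN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $\psi$ as the time, so that trajectories solve $ds/d\psi=\lambda Nh$. The field works like a canal lock, with two barriers which are never open together.

\bigskip
\textbf{A smooth field.} Let $\nu=\min(\alpha,1-\alpha)/10$. Let $u$ be a parameter with $|u-(1-\alpha)|\leq\nu$, and put $u_1=u+\nu$ and $u_2=u+2\nu$. The times $0<u<u_1<u_2<1$ are at least $\nu$ apart.

Take smooth functions $b_1,b_2\geq0$, supported in $(\frac13,\frac12)$ and $(\frac12,\frac23)$ respectively, such that $1-b_i$ has exactly two zeros, both simple. Let $V_i^-$ and $V_i^+$ be small closed intervals around its left zero and its right zero. For $0\leq s\leq1$, put
\[ h_0(s,\psi)=1-\chi_1(\psi)b_1(s)-\chi_2(\psi)b_2(s). \]
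Here the smooth functions $\chi_i:\T\to[0,1]$ depend smoothly on $u$. They coincide with the indicator functions of $(0,u_2)$ and $(u_1,1+u)$ respectively, except within distance $\varsigma_1$ of the endpoints.

There are $c_0,C_0>0$, independent of $u$ and $\varsigma_1$, such that every $h$ which is $C^1$-close enough to $h_0$ satisfies:
\begin{itemize}
\item $|\partial_sh|\leq C_0$;
\item $h\geq\frac12$ outside the supports of $b_1$ and $b_2$, and also on the support of $b_i$ when $\chi_i=0$;
\item when $\chi_i=1$, we have $\pm\partial_sh\geq c_0$ on $V_i^\pm$, while on the rest of the support of $b_i$ the function $h$ has the sign of $1-b_i$ and $|h|\geq c_0$.
\end{itemize}
While $\chi_i=1$, a trajectory can neither enter $V_i^+$ nor leave $V_i^-$. During a time interval in which each $\chi_i$ is constantly $0$ or $1$, a trajectory spends a time $O(\eta)$ in the part of the strip outside the intervals $V_i^\pm$ with $\chi_i=1$.

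We fix $\varsigma_2$ small in terms of $\nu,c_0,C_0$, and then $\varsigma_1$ small in terms of $\varsigma_2$. The number $\eta$ is taken last, so that the times $O(\eta)$ are less than $\varsigma_1$.

\bigskip
\textbf{An entire field.} The function $h_0(s,z-\alpha s)-1$ is smooth on $\T^2$ and supported in $\frac13\leq s\leq\frac23$. Truncate its Fourier series in $z$ at a high order. Then convolve in $s$ with the kernel
\[ e^{n\cos2\pi s}\Big/\int_0^1e^{n\cos2\pi t}dt, \]
with $n$ large. Adding $1$ and substituting $z=\psi+\alpha s$, we obtain an entire function $h$, invariant under $D$ and as $C^1$-close to $h_0$ as we wish on the real strip.

If $|\re s|\leq\frac1{20}$ and $\frac13\leq s'\leq\frac23$, then $\re\cos2\pi(s-s')<0$. So the kernel at $s-s'$ tends uniformly to $0$ as $n\to\infty$. For large $n$, this gives $\re h\geq\frac12$ when $|\re s|\leq\frac1{20}$, $|\im s|\leq8r$ and $|\im\psi|\leq5r$. These choices can be made uniformly in $u$. Let $M$ be a uniform bound for $|h|$ on $\{|\im s|\leq8r,\ |\im\psi|\leq5r\}$, and assume $20\eta\leq\lambda$.

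Every trajectory passes the first barrier at the latest when it opens, cannot come back across $s=\frac12$, and leaves the strip at the latest when the second barrier opens. The same holds backwards in time. So $h$ is admissible, each crossing takes a time at most $3$, and $G$ is the lift of a diffeomorphism. The variational equation gives
\begin{equation}\label{logder}
\log G'(z)=\lambda N\int\partial_sh\,d\psi+O(1),
\end{equation}
where the integral is taken along the crossing. Together with Gronwall's lemma for the second variation, this gives property 4.

\bigskip
\textbf{Contraction.} Let $J_-$ be the interval of the entry times of the trajectories which lie in $V_1^+$ at time $\varsigma_2$. These trajectories lie in $V_1^+$ during $[\varsigma_1,\varsigma_2]$, and $J_-\subset[-2\varsigma_1,\varsigma_1]$. From their entry to the time $\varsigma_2$, the integral of $\partial_sh$ is at least $c_0(\varsigma_2-\varsigma_1)-3C_0\varsigma_1>0$. Hence $|J_-|\leq e^{-cN}$ for some $c>0$.

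Now let the entry time $z$ lie between $J_-$ and $J_-+1$.
\begin{itemize}
\item From time $\varsigma_2$ to time $u_2-\varsigma_1$, the trajectory is to the left of $V_1^+$, or has not yet entered.
\item By then the second barrier is closed, so the trajectory cannot get past $V_2^-$ before time $1+u-\varsigma_1$.
\item From time $1+\varsigma_2$ on, it is to the right of $V_1^+$. So it exits at time $1+u+O(\varsigma_1)$.
\end{itemize}
The crossing lasts more than $\nu$. Except for a time $O(\varsigma_2)$, it is spent in intervals $V_i^-$ with $\chi_i=1$. So the integral in \eqref{logder} is at most $-c_0\nu/2$. After decreasing $c$, we get $G'<e^{-cN}$ outside $J_-+\Z$.

The reflection $(s,\psi)\mapsto(1-s,u-\psi)$ gives a field of the same kind, with $(u_1,u_2)$ replaced by $(1-2\nu,1-\nu)$. Therefore $G'(z)>e^{cN}$ unless $G(z)\in\alpha+J_++\Z$. Here $J_+$ is the interval of the exit times of the trajectories which lie in $V_2^-$ at time $u-\varsigma_2$. It has length at most $e^{-cN}$ and lies within $2\varsigma_1$ of $u$.

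\bigskip
\textbf{Choice of $u$.} Let $z_-\in J_-$ and $z_+\in J_+$ correspond to the midpoints of $V_1^+$ and $V_2^-$. They depend continuously on $u$, and
\[ \alpha+z_+-z_--1=u-(1-\alpha)+O(\varsigma_1). \]
Choose $u$ such that this quantity vanishes, and translate $\psi$ so that $z_-=0$. Properties 1 and 2 follow. They imply $\|G(z)\|\leq\zeta$ for $\zeta<z<1-\zeta$. Since $G(z)=1+u+\alpha+O(\varsigma_1)=2+O(\varsigma_1)$ for these $z$, property 3 holds.
\end{proof}

\section{The model}\label{sec:model}

Fix $r\geq1$ and $0<\varepsilon<\frac12$. We make the following choices, in this order.
\begin{enumerate}
\item Let $M_0=1+\cosh(16\pi r)$, and take $\lambda_0$ with $\lambda_0M_0\leq\min(10^{-3},\varepsilon/3)$. Let $r_1,\varepsilon_1$ be given by Proposition \ref{renorm} for $(r,M_0,\lambda_0)$.
\item Let $M_1$ be given by Lemma \ref{lock} for $r_1$, and take $\lambda_1$ with $\lambda_1M_1\leq\min(10^{-3},\varepsilon_1/2)$. Let $r_2,\varepsilon_2$ be given by Proposition \ref{renorm} for $(r_1,M_1,\lambda_1)$.
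\item Take $0<\kappa\leq\frac1{20}$ such that $k_E(t,z)=\kappa(E+\cos2\pi t)$ satisfies $|k_E|_{r_2}\leq\varepsilon_2$ for all $E\in[-2,2]$.
\item Take coprime positive integers $p,q$ with $0<\eta:=q\alpha-p<1/q$, and put $N=1/\eta>q$.
\end{enumerate}
By the theory of continued fractions, $q$ can be taken arbitrarily large. From now on, it is large in terms of $\alpha$ and of the first three choices. Constants denoted by $C$ do not depend on $q$.

Let $G$ and $\zeta$ be given by Lemma \ref{lock} for $r_1,\lambda_1,\eta$. For $E\in[-2,2]$, the \emph{model} is the family of recursions, indexed by $x\in\T$,
\begin{equation}\label{model}
y_{j+1}=P_j(y_j):=G\big(y_j+\kappa\eta(E+\cos2\pi\theta_j)\big),\qquad\theta_j=x+N(y_j-j\alpha).
\end{equation}
The maps $P_j$ are increasing diffeomorphisms of $\R$, and orbits are indexed by $\Z$. By Lemma \ref{lock}, the first and second derivatives of $P_j^{\pm1}$ with respect to $(x,E,y)$ are bounded by $e^{N^2}$, and
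\begin{equation}\label{speed}
1-\eta\leq y_{j+1}-y_j\leq2+\eta.
\end{equation}

\begin{definition}
The \emph{clock} of a point $(j,y)$ is $qy-pj$. A \emph{gate} is a point $(j,n)\in\Z^2$, and its \emph{phase} is $x+N(n-j\alpha)\in\T$.
\end{definition}

By \eqref{speed}, the clock increases at each step of an orbit by an amount between $2$ and $3q$. Moving the origin to a gate transforms an orbit into an orbit of \eqref{model} in which $x$ is replaced by the phase of that gate.

Since $N(p-q\alpha)=-1$, the translation of $(j,y)$ by $(q,p)$ preserves the orbits with a given $x$. It also preserves the clock. Consequently, there is $\beta\in\T$ such that every gate with clock $k$ has phase $x+k\beta$. Every $k\in\Z$ is the clock of a gate.

\begin{lemma}\label{dioph}
For every integer $k\neq0$, we have $\|k\beta\|\geq\gamma_0(2N|k|)^{-\tau_0}$.
\end{lemma}

\begin{proof}
Among the gates $(j,n)$ with clock $k$, one satisfies $N|n-j\alpha|=\|k\beta\|$. For this gate, $|k-j\eta|=q|n-j\alpha|<\frac12$, so $0<|j|\leq2N|k|$. The Diophantine condition on $\alpha$ gives the result.
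\end{proof}

Given an orbit, let $j(T)$ be the first $j\in\Z$ at which its clock is at least $T$. For an integer $T\geq1$, let $n_T(x,E)\in[0,T]$ be the value of $j(T)-j(0)$ for the orbit with $y_0=0$.

\begin{lemma}\label{mean}
For every orbit with parameters $(x,E)$, we have $|j(T)-j(0)-n_T(x,E)|\leq q$. There is a continuous function $\mu$ on $[-2,2]$ such that:
\begin{enumerate}
\item for every $E$ and almost every $x$, all orbits satisfy $j(T)/T\to\mu(E)$;
\item if $I\subset[-2,2]$ is an interval, and $\osc_In_T(x,\cdot)\leq A$ for all $x$ outside a set of measure $\delta$, then
\[ \osc_I\mu\leq\frac{A+2q}{T}+\delta; \]
\item $\mu(-2)-\mu(2)\geq\frac1{2q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orbits with the same parameters do not cross. So each of them lies between two consecutive translates of a given one by multiples of $(q,p)$. The functions $j(\cdot)$ of these two translates differ by the constant $q$. This proves the first assertion.

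Moving the origin to a gate with clock $lT$, we get
\[ |j((l+1)T)-j(lT)-n_T(x+lT\beta,E)|\leq q. \]
We sum over $l$ and apply Birkhoff's theorem to the irrational rotation by $T\beta$. Since $T$ is arbitrary, we obtain property 1, together with
\[ \Big|T\mu(E)-\int_\T n_T(x,E)\,dx\Big|\leq q. \]
Property 2 follows. For fixed $T$, we have $\osc_In_T(x,\cdot)\leq1$ for all $x$ if $I$ is short enough. Hence $\mu$ is continuous.

By property 3 of Lemma \ref{lock}, the orbit with $y_0=0$ satisfies, for $j\geq0$, $|y_j-2j|\leq\zeta$ if $E=2$, and $|y_j-j|\leq\zeta$ if $E=-2$. So $\mu(2)=1/(2q-p)$ and $\mu(-2)=1/(q-p)$, which gives property 3.
\end{proof}

\begin{proposition}\label{reduction}
For every $E\in[-2,2]$, there is a map $F_E$ of the form \eqref{qpf}, with $|f_E|_r<\varepsilon$, such that
\[ \rho(F_E)=\frac{1-\eta\mu(E)}{q}. \]
If the model with parameter $E$ is non neutral, then so is $F_E$ in the fiber direction.
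\end{proposition}

\begin{proof}
Apply Proposition \ref{renorm} with $(\gamma,\omega)=(\alpha,\eta)$, the function $h$ of Lemma \ref{lock}, and $k=k_E$. We obtain $\varphi_E$ with $|\varphi_E|_{r_1}\leq\varepsilon_1$. In the variable $y_j=z_j$, the recursion \eqref{times} is the model, with $x=-N\psi$.

Next, let $(\gamma,\omega)=(0,\alpha)$ and $h=1+u\cos2\pi s$, with $0\leq u<1$. This function is $(r,M_0,\lambda_0)$-admissible, and $\Theta=\lambda_0^{-1}(1-u^2)^{-1/2}$. Choose $u$ such that $\Theta=q$, and apply Proposition \ref{renorm} with $k=\varphi_E$. This defines $F_E$, with $|f_E|_r<\varepsilon$. The recursion \eqref{times} is now
\[ t_{i+1}=t_i+q+\varphi_E(t_i,\psi+\alpha t_i). \]
In the variable $s_i=t_i-iq$, it is $\Sigma(\alpha,\eta,\varphi_E)$, because $q\alpha\equiv\eta$ modulo $1$. So non neutrality passes from the model to $\Sigma(\alpha,\eta,\varphi_E)$, and then to $F_E$.

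Finally, in the first application, $qt_j+j=N(qy_j-pj)-Nq\psi$. For almost every $x$, it follows that $t_j/j\to\vartheta$, where $q\vartheta+1=N/\mu(E)$. Using property 2 of Proposition \ref{renorm} twice, we get $\rho(F_E)=(q+1/\vartheta)^{-1}$, which is the stated value.
\end{proof}

\section{Choice of parameters}

The scales of the induction are
\[ R_0=1,\qquad R_1=\lceil N^{20}\rceil,\qquad R_{m+1}=\lceil\exp(R_m^{1/4})\rceil\quad(m\geq1). \]
For $m\geq0$, let
\[ \sigma_m=(1+2^{-m})\sqrt N,\qquad g_m=2\lceil N\rceil^2R_m,\qquad L_m=\lceil R_{m+1}^{1/2}\rceil,\qquad \ell_m=2^{-40g_m}, \]
and
\[ \delta_0=e^{-\sqrt N},\qquad\delta_{m+1}=e^{-L_m/4}. \]
Given any constant $A$, the following inequalities hold for all $m\geq0$ once $N$ is large:
\begin{equation}\label{scales}
g_m+2^mN^2\leq R_{m+1}^{1/8},\qquad e^{-g_m}\leq\delta_m\leq R_{m+1}^{-A},\qquad R_{m+1}^5\,\ell_m^{-3}\leq R_{m+2}^{1/4}.
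\end{equation}
The first one follows from the definition of $R_{m+1}$. For the second one, when $m\geq1$, we compare $|\log\delta_m|\sim\frac14R_m^{1/2}$ with $\log R_{m+1}\sim R_m^{1/4}$; the case $m=0$ is immediate. The third one follows from the first one by taking logarithms. By Lemma \ref{dioph}, we also have
\begin{equation}\label{sep}
\|k\beta\|>\delta_m\qquad\text{for }0<|k|\leq R_{m+1}^2.
\end{equation}
We denote by $\mathcal J_m$ the subdivision of $[-2,2]$ into closed intervals of length $\ell_m$. Each $\mathcal J_{m+1}$ refines $\mathcal J_m$.

\section{Weights, peaks}

To an orbit of \eqref{model}, we attach positive \emph{weights} $w_j$, defined up to a common factor by $w_{j+1}=w_j/P_j'(y_j)$. The derivative from time $j$ to time $i$ is then $w_j/w_i$. Differentiating \eqref{model} gives, for $a<b$,
\begin{equation}\label{variation}
w_b\,dy_b-w_a\,dy_a=\kappa\eta\sum_{j=a}^{b-1}\tilde w_j\,\big(dE-2\pi\sin(2\pi\theta_j)\,dx\big),\qquad\tilde w_j=\frac{w_j}{1-2\pi\kappa\sin2\pi\theta_j}.
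\end{equation}
Note that $\frac23w_j\leq\tilde w_j\leq2w_j$.

\begin{definition}
A time $j$ is an \emph{$m$-peak} of the orbit if
\[ w_i\leq w_je^{\sigma_m|i-j|}\qquad\text{for }|i-j|\leq R_m. \]
An interval of integers is \emph{$m$-contracting} if $w_j\leq e^{g_m-\sigma_m(i-j)}w_i$ for all $j\leq i$ in this interval. It is \emph{$m$-expanding} if $w_i\leq e^{g_m-\sigma_m(i-j)}w_j$ for all $j\leq i$ in this interval.
\end{definition}

Every $(m+1)$-peak is an $m$-peak. Let $x_E\in[0,\frac12]$ be the point at which $|E+\cos2\pi x_E|$ is minimal. The function $E\mapsto x_E$ is non decreasing and $\frac12$-H\"older continuous.

\begin{lemma}\label{base}
If $j$ is a $0$-peak, then
\begin{equation}\label{critical}
\|y_j\|\leq\zeta\qquad\text{and}\qquad\|y_j+\kappa\eta(E+\cos2\pi\theta_j)\|\leq\zeta.
\end{equation}
If \eqref{critical} holds and $n$ is the integer nearest to $y_j$, then $\theta_j$ and the phase of the gate $(j,n)$ are both within $\delta_0/4$ of the same point $\pm x_E$.
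\end{lemma}

\begin{proof}
At a $0$-peak, $P'_{j-1}(y_{j-1})\leq e^{\sigma_0}$ and $P_j'(y_j)\geq e^{-\sigma_0}$. Since $2e^{\sigma_0}<\zeta^{-1}$, properties 1 and 2 of Lemma \ref{lock} give \eqref{critical}. In turn, \eqref{critical} implies $|E+\cos2\pi\theta_j|\leq2N\zeta/\kappa$. So $\theta_j$ is within $C\sqrt{N\zeta}$ of $\pm x_E$, and the phase of the gate is within $N\zeta$ of $\theta_j$.
\end{proof}

We can therefore speak of the gate of a peak, and of its phase $\phi$. We call the peak positive if $\sin2\pi\phi\geq0$, and negative otherwise. For $I\subset[-2,2]$, let $B_m^\pm(I)\subset\T$ be the set of the phases of the $m$-peaks of sign $\pm$, taken over all $E\in I$, all $x$ and all orbits. Put $B_m(I)=B_m^+(I)\cup B_m^-(I)$.

\begin{lemma}\label{maximum}
Consider an orbit and an interval of integers $[a,b]$.
\begin{enumerate}
\item For every $j\in[a,b]$, there is $j^*\in[a,b]$ with $w_j\leq w_{j^*}e^{-\sigma_m|j-j^*|}$, such that either $j^*$ is an $m$-peak in $(a,b)$, or $j^*$ is at distance less than $R_m$ from $\{a,b\}$.
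\item If $(a,b)$ contains no $m$-peak, there is $j_0\in[a,b]$ such that $[a,j_0-g_m]$ is $m$-expanding and $[j_0+g_m,b]$ is $m$-contracting. Either interval may be empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j^*$ maximize $w_ie^{-\sigma_m|i-j|}$ over $i\in[a,b]$. By the triangle inequality, $w_i\leq w_{j^*}e^{\sigma_m|i-j^*|}$ on $[a,b]$. This gives property 1.

Suppose that $(a,b)$ contains no $m$-peak. Consecutive weights have ratio at most $e^{N^2}$. So property 1, applied to a subinterval $[a',b']$ containing $j$, gives
\[ w_j\leq e^{g_m}\max\big(w_{a'}e^{-\sigma_m(j-a')},\ w_{b'}e^{-\sigma_m(b'-j)}\big). \]
Let $j_0$ minimize $w$ on $[a,b]$. For $j_0+g_m\leq j\leq i\leq b$, take $[a',b']=[j_0,i]$. The first term on the right is then less than $w_{j_0}\leq w_j$, so $w_j$ is bounded by the second term. This proves that $[j_0+g_m,b]$ is $m$-contracting. The other interval is treated symmetrically.
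\end{proof}

\begin{lemma}\label{stable}
Suppose that $[a,a+L_m]$ is $m$-contracting for an orbit. If each of $x,E,y_a$ is changed by at most $e^{-10g_m}$, then the new orbit satisfies
\[ w_j\leq e^{-L_m/2}w_{a+L_m}\qquad\text{for }a\leq j\leq a+R_m. \]
The symmetric statement holds for an $m$-expanding interval $[b-L_m,b]$, when $x,E,y_b$ are changed.
\end{lemma}

\begin{proof}
We show by induction on $i\leq a+L_m$ that, under all such changes, $y_i$ moves by at most $e^{-7g_m}$. Suppose that this holds before time $i$. The bounds on the derivatives of $P_j^{\pm1}$ show that each $\log P_j'(y_j)$ with $a\leq j<i$ moves by at most $1$. Hence all the perturbed orbits satisfy
\[ w_j/w_i\leq e^{g_m-(i-j)}\qquad\text{for }a\leq j\leq i. \]
By \eqref{variation}, the derivatives of $y_i$ with respect to $(x,E,y_a)$ are at most $Ce^{g_m}$. This completes the induction. We conclude by taking $i=a+L_m$, since $g_m+R_m\leq L_m/2$. For an expanding interval, we use the inverse maps.
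\end{proof}

\section{Inductive lemma}

\begin{definition}
An interval $J\in\mathcal J_0$ is \emph{good} if
\begin{equation}\label{nr0}
\|2x_E+k\beta\|>e^{-N^{1/3}}\qquad\text{for all }E\in J,\ |k|\leq N^2R_1.
\end{equation}
For $m\geq1$, an interval $J\in\mathcal J_m$ is \emph{good} if it is contained in a good interval of $\mathcal J_{m-1}$ and
\begin{equation}\label{nr}
\|\phi^+-\phi^-+k\beta\|>\delta_m\qquad\text{for all }\phi^\pm\in B_m^\pm(J),\ |k|\leq N^2R_{m+1}.
\end{equation}
\end{definition}

By Lemma \ref{base}, \eqref{nr0} implies \eqref{nr} for $m=0$. Moreover, \eqref{nr0} with $k=0$ shows that, if $E$ lies in a good interval, then
\begin{equation}\label{transv}
\pm\sin2\pi\theta_j\geq e^{-\sqrt N/2}\qquad\text{at every peak $j$ of sign }\pm.
\end{equation}
We shall prove by induction that every good $J\in\mathcal J_m$ has the following property:
\begin{equation}\label{cover}\tag{$\mathcal P_m$}
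B_m(J)\text{ is covered by at most }R_{m+1}^{1/4}\text{ intervals of length }\delta_m.
\end{equation}
For $m=0$, two intervals suffice, by Lemma \ref{base}.

\begin{lemma}\label{stretch}
Let $J\in\mathcal J_m$ satisfy \eqref{cover}, let $E\in J$ and $x\in\T$, and write $R=R_{m+1}$.
\begin{enumerate}
\item Any interval of length $R^2$ contains at most $R^{1/4}$ integers $k$ with $x+k\beta\in B_m(J)$.
\item If an orbit satisfies $w_a\leq e^{\sigma_{m+1}R}w_{a+R}$, then $[a,a+R]$ contains an $m$-contracting interval of length $L_m$. If it satisfies $w_{a+R}\leq e^{\sigma_{m+1}R}w_a$, then $[a,a+R]$ contains an $m$-expanding interval of length $L_m$.
\item For every $T\in\R$, some orbit has an $m$-contracting interval of length $L_m$ on which its clock is within $4qR$ of $T$. The same holds with ``expanding'' in place of ``contracting''.
\end{enumerate}
\end{lemma}

\begin{proof}
Property 1 follows from \eqref{cover} and \eqref{sep}.

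The gates of the peaks of an orbit have distinct clocks. By property 1, the $m$-peaks therefore cut $[a,a+R]$ into at most $R^{1/4}+1$ pieces. Suppose that there is no $m$-contracting interval of length $L_m$. By Lemma \ref{maximum}, each piece $[a',b']$ is $m$-expanding apart from at most $2L_m$ final steps. Hence
\[ \log(w_{a'}/w_{b'})\geq\sigma_m(b'-a')-5N^2L_m. \]
Summing over the pieces and using \eqref{scales}, we get
\[ \log(w_a/w_{a+R})\geq\sigma_mR-5N^2L_m(R^{1/4}+1)>\sigma_{m+1}R. \]
This proves the first half of property 2, and the second half is symmetric.

By \eqref{speed}, the interval of initial values $T/q\leq y_0\leq T/q+1$ has an image of length at most $2R+2$ after $R$ steps. So one of these orbits satisfies $w_0\leq(2R+2)w_R$, and property 2 applies to it. Going $R$ steps backwards gives an expanding interval. This proves property 3.
\end{proof}

\begin{lemma}[Inductive lemma]\label{inductive}
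Let $J\in\mathcal J_m$ be good and satisfy \eqref{cover}. There is a family of at most $R_{m+2}^{1/4}$ functions $\xi:J\to\R$, each carrying a sign $\pm$, such that:
\begin{enumerate}
\item a function of sign $\pm$ satisfies $\frac17\leq\pm\xi'\leq e^{\sqrt N}$;
\item for $E\in J$, every point of $B^\pm_{m+1}(\{E\})$ is within $e^{-L_m/3}$ of $\xi(E)$ modulo $1$, for some $\xi$ of sign $\pm$.
\end{enumerate}
In particular, every $J'\in\mathcal J_{m+1}$ contained in $J$ satisfies $(\mathcal P_{m+1})$.
\end{lemma}

\begin{proof}
Write $R=R_{m+1}$ and $L=L_m$.

\bigskip
\textbf{Classes of peaks.} Consider an $(m+1)$-peak of an orbit with $E\in J$. Move the origin to its gate, so that the peak is at time $0$ and its phase is $x\in[0,1)$. By property 2 of Lemma \ref{stretch}, there are an $m$-contracting interval $[a,a+L]\subset[-R,0]$ and an $m$-expanding interval $[b-L,b]\subset[0,R]$. By \eqref{speed}, $|y_a|,|y_b|\leq3R$.

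We classify these data according to the sign of the peak, the integers $a$ and $b$, and the intervals of the grid $\ell_m\Z$ which contain $x$, $y_a$ and $y_b$. There are at most $CR^4\ell_m^{-3}\leq R_{m+2}^{1/4}$ classes. We shall construct one function $\xi$ for each class.

Fix a class, say a positive one, and one of its members $(\bar x,\bar E,\bar y_a,\bar y_b)$. All the members of the class lie in the box
\[ \mathcal B=\{(x,E,y,y'):\ |x-\bar x|\leq e^{-10g_m},\ E\in J,\ |y-\bar y_a|\leq\ell_m,\ |y'-\bar y_b|\leq\ell_m\}, \]
and they satisfy the equation
\begin{equation}\label{bvp}
P_{b-1}\circ\dots\circ P_a(y)=y'.
\end{equation}

\textbf{The positive peaks dominate.} Take any solution of \eqref{bvp} in $\mathcal B$, whether or not it comes from a member of the class, and consider the corresponding orbit on $[a,b]$. The gates of its $m$-peaks have clocks $k$ with $|k|\leq N^2R$, and phases $x+k\beta$. Since $\bar x\in B_m^+(J)$ and $|x-\bar x|\leq\delta_m$, condition \eqref{nr} shows that all these peaks are positive.

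Lemma \ref{stable} applies at both ends. So every weight at distance at most $R_m$ from $\{a,b\}$ is at most $e^{-L/2}\max_{[a,b]}w$. In particular, the maximum is attained at an $m$-peak. Let $W$ be the sum of the weights of the $m$-peaks in $(a,b)$, so that $W\geq\max_{[a,b]}w$. By property 1 of Lemma \ref{maximum}, the sum of all the other weights on $[a,b]$ is at most
\[ 2W\sum_{n\geq1}e^{-\sigma_mn}+(2R+1)e^{-L/2}W\leq4e^{-\sqrt N}W. \]
Put $S_0=\sum_{j=a}^{b-1}\tilde w_j$ and $S_1=\sum_{j=a}^{b-1}\tilde w_j\sin2\pi\theta_j$. By \eqref{transv},
\[ \tfrac12e^{-\sqrt N/2}W\leq S_1\leq S_0\leq3W. \]
By \eqref{variation}, the left side of \eqref{bvp} has a negative $x$-derivative at every solution in $\mathcal B$. Moreover, along the set of solutions,
\begin{equation}\label{slope}
dx=\frac{S_0}{2\pi S_1}\,dE+\frac{w_a\,dy-w_b\,dy'}{2\pi\kappa\eta S_1}.
\end{equation}
The coefficient of $dE$ lies in $[\frac17,e^{\sqrt N}]$. The coefficients of $dy$ and $dy'$ are at most $e^{-L/3}$ in absolute value.

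\bigskip
\textbf{Conclusion.} For fixed $(E,y,y')$, equation \eqref{bvp} has at most one solution $x$ in the box, because the derivative has the same strict sign at all solutions. Starting from $(\bar x,\bar E,\bar y_a,\bar y_b)$, we continue the solution along segments in the variables $(E,y,y')$. By \eqref{slope}, $x$ moves by at most $(e^{\sqrt N}+2)\ell_m<e^{-10g_m}$, so it does not leave the box.

The solutions in $\mathcal B$ therefore form a graph $x=\Xi(E,y,y')$ over the whole range of $(E,y,y')$. By \eqref{slope}, the function $\xi(E)=\Xi(E,\bar y_a,\bar y_b)$ has properties 1 and 2 for this class. For a negative class, only the sign of $S_1$ changes. The last assertion holds because $e^{\sqrt N}\ell_{m+1}+2e^{-L/3}\leq\delta_{m+1}$.
\end{proof}

By induction, Lemmas \ref{stretch} and \ref{inductive} apply to every good interval.

\section{Elimination of resonances}

Let $\mathcal E$ be the compact set of the parameters which lie in a good interval of $\mathcal J_m$ for every $m$. We now estimate the set of values of $\mu$ which are lost at each step.

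\begin{lemma}\label{loss0}
The intervals of $\mathcal J_0$ which are not good are covered by at most $N^{23}$ intervals $I$, each of which satisfies $\osc_I\mu\leq\exp(-N^{1/3}/3)$.
\end{lemma}

\begin{proof}
They are covered by the sets $\{E:\|2x_E+k\beta\|\leq2e^{-N^{1/3}}\}$ with $|k|\leq N^2R_1$. Each of these sets consists of at most two intervals, on each of which $x_E$ varies by at most $2e^{-N^{1/3}}$. Let $I$ be such an interval. The $\delta_0$-neighbourhood $Z$ of $\{\pm x_E:E\in I\}$ has measure at most $5e^{-N^{1/3}}$.

Let $T=\lfloor\exp(N^{1/3}/2)\rfloor$, and suppose that $x+k\beta\notin Z$ for $0\leq k\leq T$. Consider the orbits with $y_0=0$ and $E\in I$. Suppose that, at a time $j\geq0$, they are all within $\zeta$ of the same gate, whose clock is at most $T$. By Lemma \ref{base}, the second inequality in \eqref{critical} fails. So $\|y_{j+1}\|\leq\zeta$, and by continuity the integer nearest to $y_{j+1}$ does not depend on $E\in I$.

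By induction, $\osc_In_T(x,\cdot)\leq1$. Lemma \ref{mean} then gives
\[ \osc_I\mu\leq\frac{1+2q}T+5(T+1)e^{-N^{1/3}}\leq\exp(-N^{1/3}/3).\qedhere \]
\end{proof}

\begin{lemma}\label{wegner}
Let $J\in\mathcal J_m$ be good, and let $I\subset J$ be an interval of length at most $21\delta_{m+1}$. Then $\osc_I\mu\leq\delta_{m+1}^{1/5}$.
\end{lemma}

\begin{proof}
Write $R=R_{m+1}$, $L=L_m$ and $\delta=\delta_{m+1}$. By Lemma \ref{inductive} and \eqref{scales}, $B_{m+1}(I)$ is contained in a set of measure at most
\[ R_{m+2}^{1/4}(21e^{\sqrt N}+1)\delta\leq\delta^{1/2}. \]
Let $T=\lfloor\delta^{-1/4}\rfloor$, which is much larger than $R^2$. Outside a set of measure $2\delta^{1/4}$, the point $x$ satisfies
\begin{equation}\label{free}
x+k\beta\notin B_{m+1}(I)\qquad\text{for }0\leq k\leq T.
\end{equation}
Fix such an $x$, and fix $E_0\in I$.

By property 1 of Lemma \ref{stretch}, there are intervals $\Delta_1\subset[0,R^2]$ and $\Delta_2\subset[T-R^2,T]$, of length $N^2R$, which contain no integer $k$ with $x+k\beta\in B_m(J)$. We apply property 3 of the same lemma at their midpoints, with the parameter $E_0$. It gives:
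\begin{itemize}
\item a point $(a,y)$, with clock within $4qR$ of the midpoint of $\Delta_1$, whose orbit is $m$-contracting on $[a,a+L]$;
\item a point $(b,y')$, with clock $T'$ within $4qR$ of the midpoint of $\Delta_2$, whose orbit is $m$-expanding on $[b-L,b]$.
\end{itemize}
Every translate $(b+lq,y'+lp)$, $l\in\Z$, has the same properties as $(b,y')$.

We claim that, for $E\in I$, the orbit through $(a,y)$ passes through none of these translates. Suppose that it passes through one of them, which we rename $(b,y')$. Then $b>a+2R$, by comparison of the clocks. Lemma \ref{stable} applies at both ends, so the maximum of $w$ on $[a,b]$ is attained at an $m$-peak. The clock of its gate is not in $\Delta_1\cup\Delta_2$, hence it lies between these two intervals. The clock increases by at most $3q$ at each step, and $N^2R/2-4qR-1\geq3qR$. So this peak is at distance at least $R$ from $a$ and from $b$. Being a maximum of $w$, it is an $(m+1)$-peak. This contradicts \eqref{free}, and proves the claim.

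By the claim, the clock of this orbit at time $b+lq$ is never equal to $T'$. By continuity, whether it is larger or smaller than $T'$ does not depend on $E\in I$. So $j(T')$ varies by at most $q$ on $I$. Furthermore, both $a-j(0)$ and $j(T)-j(T')$ lie in $[0,R^2]$. The first assertion of Lemma \ref{mean} now gives $\osc_In_T(x,\cdot)\leq3R^2$. By property 2 of that lemma,
\[ \osc_I\mu\leq\frac{3R^2+2q}{T}+2\delta^{1/4}\leq\delta^{1/5}.\qedhere \]
\end{proof}

\begin{proposition}\label{goodset}
The set $\mu(\mathcal E)$ has Lebesgue measure at least $\frac1{4q}$. For every $E\in\mathcal E$, the model is non neutral.
\end{proposition}

\begin{proof}
Let $J\in\mathcal J_m$ be good, and let $J'\subset J$ be an interval of $\mathcal J_{m+1}$ which is not good. By Lemma \ref{inductive}, there are two functions $\xi^+,\xi^-$ of opposite signs, and an integer $k$ with $|k|\leq N^2R_{m+2}$, such that
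\[ \|\xi^+(E)-\xi^-(E)+k\beta\|\leq3\delta_{m+1}\qquad\text{for all }E\in J'. \]
The function $\xi^+-\xi^-$ has derivative at least $\frac27$, and it varies by less than $\frac12$ on $J$. So this inequality defines a subinterval of $J$ of length at most $21\delta_{m+1}$. As $J$, $\xi^\pm$ and $k$ vary, the number of these subintervals is at most
\[ 4\ell_m^{-1}\cdot R_{m+2}^{1/2}\cdot(2N^2R_{m+2}+1)\leq R_{m+2}^2. \]
By Lemmas \ref{loss0} and \ref{wegner} and by \eqref{scales}, the set $\mu([-2,2]\setminus\mathcal E)$ has measure at most
\[ N^{23}\exp(-N^{1/3}/3)+\sum_{m\geq0}R_{m+2}^2\,\delta_{m+1}^{1/5}\leq\frac1{4N}\leq\frac1{4q}. \]
By Lemma \ref{mean}, $\mu([-2,2])$ is an interval of length at least $\frac1{2q}$. This proves the first assertion.

If $E\in\mathcal E$, then for every $m$, property 3 of Lemma \ref{stretch} provides an $m$-contracting interval and an $m$-expanding interval of length $L_m$. The derivative is at most $e^{-L_m}$ along the first one, and at least $e^{L_m}$ along the second one. Since $L_m\to\infty$, the model is non neutral.
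\end{proof}

\section{Non reducibility}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $r\geq1$ and $\varepsilon<\frac12$. Choose a rational number $l/n$ with $n\geq1$ and $|\rho_0-l/n|<\varepsilon/2$. The first coordinate $\alpha_1$ of $\alpha$ is a Diophantine number, and we may assume $0<\alpha_1<1$. Carry out the construction of Section \ref{sec:model} with $\alpha_1$, $nr$ and $\varepsilon/2$. For $E\in\mathcal E$, let $F$ be the map \eqref{qpf} defined by
\[ f(x,y)=\frac ln+\frac1nf_E(x_1,ny). \]
Then $|f-\rho_0|_r<\varepsilon$, and $1+\partial_yf>0$ by Cauchy's estimates. The map $(x,y)\mapsto(x_1,ny)$ sends the orbits of $F$ onto those of $F_E$, and the fiber derivatives along corresponding orbits are equal. By Proposition \ref{reduction},
\[ \rho(F)=\frac ln+\frac{1-\eta\mu(E)}{nq}. \]
By Proposition \ref{goodset}, these numbers form a compact set $\mathcal R$ of positive measure, and each of these maps $F$ is non neutral.

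Take orbit segments whose lengths tend to infinity and along which the average of $\log(1+\partial_yf)$ is at most $-c<0$. Any weak limit of the uniform measures on these segments is invariant and has exponent at most $-c$. One of its ergodic components has a negative exponent. The expanding segments give in the same way an ergodic measure with a positive exponent.
\end{proof}

We can now answer the question of \cite{FK}.

\begin{corollary}[No nonlinear Eliasson theorem]\label{cor}
Let $\alpha\in\R^d$ be Diophantine, and let $\rho_0\in\R$ and $r,\varepsilon>0$. There is a real analytic map $F$ of the form \eqref{qpf}, with $|f-\rho_0|_r<\varepsilon$, such that:
\begin{enumerate}
\item the vector $(\alpha,\rho(F))$ is Diophantine;
\item $F$ is not topologically conjugate to a translation, and in particular it is not reducible;
\item $F$ is not almost reducible.
\end{enumerate}
\end{corollary}

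\begin{proof}
By the Borel-Cantelli lemma, $(\alpha,\rho)$ is Diophantine for almost every $\rho$. Choose such a $\rho$ in $\mathcal R$, and let $F$ be given by Theorem \ref{main}.

If $F$ were topologically conjugate to a translation, the vector of this translation would be, modulo $\Z^{d+1}$, the image of $(\alpha,\rho)$ under an element of $GL(d+1,\Z)$. The translation would then be uniquely ergodic, whereas $F$ has two distinct ergodic measures.

A smooth fibered conjugacy preserves the Lyapunov exponents of invariant measures. All the exponents of a map which is $C^1$-close to a translation are close to $0$. Hence $F$ is not almost reducible.
\end{proof}

\end{document}
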